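# Learning to Allocate in Subadditive Online Combinatorial Auctions

Claude

*Autonomous unpublished manuscript*

## Abstract

In an online combinatorial auction, buyers with independent random valuations arrive one at a time, and $m$ items must be assigned to them irrevocably. For subadditive valuations, Correa and Cristi proved that a $(6+\varepsilon)$-competitive algorithm exists. Their algorithm is defined by a fixed point in exponentially many dimensions, and, to our knowledge, the best ratio achieved in polynomial time is $O(\log\log m)$. We give a polynomial-time $(16/3+\varepsilon)$-competitive algorithm that uses only samples, value queries, and demand queries. This also improves on the ratio known with unlimited computation. The algorithm (called SD-Jr) replaces the fixed point with an average of product distributions generated by simple dynamics, and reconstructs these distributions on demand. The ratio $16/3+\varepsilon$ requires knowing the arrival order, while a variant is $(6+\varepsilon)$-competitive for adversarial orders. When the distributions are listed explicitly, we also obtain a truthful mechanism.

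## 1 Introduction

*Prophet inequalities* compare an online algorithm, which knows only the distribution of future values, with the best decision in hindsight. For a single item, the optimal ratio is $2$ [16]. A central line of work extends this guarantee to *combinatorial auctions*, where $n$ buyers have values for bundles of $m$ items. For fractionally subadditive (XOS) valuations, the ratio $2$ is still attainable [13]. It can be approached efficiently [8] and from polynomially many samples [10].

The larger class of *subadditive* valuations, which requires only the absence of complementarities, is much less understood. Offline, Feige [11] gives a polynomial-time $2$-approximation using demand queries. Value queries alone do not suffice [17]. Online, Feldman, Gravin, and Lucier [13] obtain the ratio $O(\log m)$, which Dütting, Kesselheim, and Lucier [9] improve to $O(\log\log m)$ in polynomial time. Correa and Cristi [6] prove that the constant $6+\varepsilon$ is achievable. In their algorithm, each buyer draws a vector of item scores from a distribution supplied by Kakutani's fixed-point theorem. These distributions range over exponentially many vectors, and the proof gives no efficient way to find them or to sample from them. This leaves open whether a constant ratio is possible in polynomial time, or even from polynomially many samples.

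A similar obstacle arises in sequential games. Celli, Marchesi, Bianchi, and Gatti [5] seek a correlated distribution over exponentially many plans, and observe that multiplying the players' average strategies need not produce one with the required guarantees. Their algorithm CFR-Jr leaves learning to local regret minimizers, reconstructs a product distribution from each iterate without writing down the normal form, and returns the average of these products. We likewise use dynamics to avoid the fixed point of [6], and we borrow the averaging step, although a single iterate would also suffice. Generic learning algorithms are not available for the task. No-regret bidding in simultaneous second-price auctions is NP-hard even for unit-demand buyers [7], and correlated equilibria of games with exponentially many strategies are PPAD-hard in general [2]. Both the dynamics and the reconstruction must therefore be designed for the problem at hand.

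**Original contributions.** We give a polynomial-time, sample-based, $(16/3+\varepsilon)$-competitive algorithm for subadditive buyers who arrive in a known order (Theorem 4). First, local regret minimizers assign each buyer a tentative bundle (Theorem 1). Then, we introduce score dynamics that resolve the conflicts among these bundles. Every iterate can be sampled exactly at a cost independent of the iteration number (Theorem 2), and the total loss against a $3/16$ share is bounded independently of the number of iterations (Theorem 3). The result is an online contention resolution scheme, in the spirit of [14], that works for all subadditive valuations at once. Finally, we obtain the ratio $6+\varepsilon$ for adversarial orders (Theorem 5) and a truthful implementation for explicit distributions (Theorem 6).

Several ingredients come from earlier work. The threshold rule, the "mirror" argument, and the symmetry among three copies of the scores are due to Correa and Cristi [6]. Answering competitors with a fresh sample of their bids is an idea of Feldman, Fu, Gravin, and Lucier [12]. Feige's offline rounding [11] also uses a large random structure of which each item sees only a small part. For one item, our dynamics reduce to the height recursion of a branching process (see [1]). The new ingredients are the explicit joint law of the scores across items, its efficient sampler, and the unequal treatment of earlier and later buyers that brings the ratio below $6$.

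## 2 Preliminaries

### 2.1 Online combinatorial auctions and oracles

Let $M$ be a set of $m$ items. A *valuation* is a monotone function $v:2^M\to\mathbb R_{\ge0}$ with $v(\varnothing)=0$. All valuations in this paper are *subadditive*, *i.e.*, $v(S\cup S')\le v(S)+v(S')$ for all $S,S'\subseteq M$.

Buyer $i\in[n]$ has a valuation $v_i\sim\mathcal D_i$, independent of the others. Except in Theorem 5, buyers arrive in the order $1,\dots,n$. When buyer $i$ arrives, the algorithm gains access to $v_i$ and gives her a set $A_i$ of remaining items. Let $\mathrm{opt}(v)$ be the maximum of $\sum_i v_i(O_i)$ over disjoint bundles $O_1,\dots,O_n$, and let $\mathrm{OPT}=\mathbb E[\mathrm{opt}(v)]<\infty$. An algorithm is *$c$-competitive* if $\mathbb E[\sum_i v_i(A_i)]\ge \mathrm{OPT}/c$.

The algorithm may draw samples from each $\mathcal D_i$. It accesses real and sampled valuations through two standard oracles. A *value query* returns $v(S)$. A *demand query* at prices $q\in\mathbb R_{\geq 0}^M$ returns a set maximizing $v(S)-\sum_{j\in S}q_j$, with a fixed tie-breaking rule. Each sample and each query counts as one step.

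### 2.2 Requests and scores

**Definition 1.** A *request rule* maps a buyer $i$ and a valuation $v_i$ to a random set $S_i\subseteq M$, using fresh randomness at every call. For $v_i\sim\mathcal D_i$, let $x_{ij}=\Pr[j\in S_i]$. The *load* of the rule is $\max_j\sum_i x_{ij}$, and its *value* is $\sum_i\mathbb E[v_i(S_i)]$.

A *score vector* is an element of $\mathbb Z_{\ge0}^M$. Maxima, minima, and products of vectors are taken coordinatewise, and an empty maximum is the zero vector. We write $\mathbf 1_S$ for the indicator vector of $S$.

The *threshold rule* of [6] turns independent random score vectors $b_1,\dots,b_n$ into an online allocation. Before any arrival, it draws independent copies $b_1',\dots,b_n'$ and sets $Y=\max_k b_k'$. Item $j$ then goes to the first buyer $i$ with $b_{ij}>Y_j$, if there is one.

## 3 Requests in subadditive auctions

We first obtain a good request rule by regret minimization. We then show why controlling each item separately is not enough to serve the requests.

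### 3.1 Learning requests with local regret minimizers

Algorithm 1 completes the buyer's valuation to a full profile by sampling. Each item then adjusts its own price by online gradient descent [18], and the buyer's request is drawn from her empirical play. Both steps are standard. The accuracy parameter is $\delta\in(0,1)$.

**Algorithm 1.** $\mathrm{Request}(i,v_i)$

1. Draw $v_k\sim\mathcal D_k$ for every $k\ne i$. Let $\mu=\max_k v_k(M)$, and return $\varnothing$ if $\mu=0$.
2. Set $\eta=\delta\mu/(mn^2)$, $L=\lceil 2mn^2/\delta^2\rceil$, and $q^1=0$.
3. For $\ell=1,\dots,L$, let $S_k^\ell$ be the demand of $v_k$ at prices $q^\ell$. Let $d_j^\ell=|\{k:j\in S_k^\ell\}|$, and set $q_j^{\ell+1}=\max\{0,\,q_j^\ell+\eta(d_j^\ell-1)\}$.
4. Draw $\ell\in[L]$ uniformly. Return $S_i^\ell$ with probability $1/(1+\delta)$, and $\varnothing$ otherwise.

**Theorem 1.** *Algorithm 1 is a request rule with load at most $1$ and value at least $(1-2\delta)\mathrm{OPT}$. Each call uses $n-1$ samples and $O(mn^3/\delta^2)$ queries.*

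*Proof sketch.* Prices stay bounded, so the average excess demand for each item is small. Each price has low regret against the price zero, so the average value is nearly optimal. The full proof is in Appendix A. ∎

### 3.2 Marginal guarantees are not sufficient

For XOS valuations, it suffices to give a buyer each requested item with constant probability. A standard set-cover construction shows that this fails for subadditive valuations.

**Example.** Let $M=\mathbb F_2^d\setminus\{0\}$ and $C_y=\{j\in M:\langle j,y\rangle=1\}$. Let $v(S)$ be the least number of sets $C_y$ needed to cover $S$. This is a subadditive valuation. We have $v(M)=d$, since fewer than $d$ linear forms have a common nonzero root.

Suppose that buyer 1 requests $M\setminus C_y$ for a uniform $y\in\mathbb F_2^d$. Buyer 2 has valuation $v$ and requests $M$ with probability $1/2$. The load is $1$. If buyer 1 is served in full, then buyer 2 receives each requested item with probability $1/2$. Yet her bundle $C_y$ is worth at most $v(M)/\log_2(m+1)$.

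We therefore aim for a joint property: a constant number of suitably coupled copies of the allocated bundle should cover the whole request.

## 4 Score dynamics with joint distribution reconstruction (SD-Jr)

Fix a request rule with load at most $1$. At each iteration, a buyer samples scores from the previous iteration and outbids them by one unit on her request. Under the threshold rule, she faces earlier buyers twice: their real scores remove items, and their sampled scores enter $Y$. She faces later buyers only through $Y$. For this reason, she samples earlier buyers more often. We draw a *pattern* $(r,s)$ from the following law:

| $(r,s)$ | $(2,1)$ | $(1,1)$ | $(1,0)$ |
|---|---|---|---|
| probability | $1/4$ | $1/2$ | $1/4$ |

Thus $\mathbb E[r]=5/4$ and $\mathbb E[s]=3/4$.

**Definition 2.** The random vectors $g_i^t$ and $b_i^t$ are defined as follows. Let $g_i^0=0$, and for every $t\ge0$ let
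$$b_i^t=g_i^t\,\mathbf 1_{S_i},$$
where $S_i$ is an independent request of buyer $i$. For $t\ge1$, draw a pattern $(r,s)$. Independently draw $r$ copies of $b_k^{t-1}$ for each $k<i$, and $s$ copies of $b_k^{t-1}$ for each $k\ge i$. Let $h$ be the maximum of these copies, and set $g_i^t=\mathbf 1_M+h$.

Let $\beta_i^t$ be the law of $b_i^t$, which is supported on $\{0,\dots,t\}^M$. As in CFR-Jr [5], the output of the dynamics is the average of the products,
$$\bar\beta^T=\frac1T\sum_{t=1}^T\bigotimes_{i\in[n]}\beta_i^t .$$

Expanding Definition 2 directly takes time exponential in $t$. Algorithm 2 avoids this by passing down only the items whose scores can still affect the answer.

**Algorithm 2.** $\mathrm{Score}(i,t,U)$

1. If $t=0$ or $U=\varnothing$, return $0$.
2. Draw a pattern $(r,s)$ and set $h=0$.
3. For each $k\in[n]$, do the following $r$ times if $k<i$, and $s$ times if $k\ge i$: draw a fresh request $S$ of buyer $k$, and set $h\leftarrow\max\{h,\mathrm{Score}(k,t-1,U\cap S)\}$.
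4. Return $(\mathbf 1_M+h)\,\mathbf 1_U$.

**Theorem 2.** *The output of $\mathrm{Score}(i,t,U)$ is distributed as $g_i^t\mathbf 1_U$. For every $t$, the expected number of requests drawn is at most $168\,n|U|$.*

Intuitively, an item reaches a recursive call only if it belongs to every request on the path to that call. The calls containing a fixed item form a branching process. The load bound and the choice of patterns make this process subcritical (see Appendix B).

The online algorithm draws one iteration of $\bar\beta^T$ and applies the threshold rule to it.

**Algorithm 3.** SD-Jr

1. Draw $t\in[T]$ uniformly.
2. For each $k\in[n]$, draw a fresh request $S_k'$ of buyer $k$ and set $b_k'=\mathrm{Score}(k,t,S_k')$. Let $Y=\max_k b_k'$.
3. When buyer $i$ arrives, compute her request $S_i$ from $v_i$ and set $b_i=\mathrm{Score}(i,t,S_i)$. Give her every remaining item $j$ with $b_{ij}>Y_j$.

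Fix a buyer $i$, a valuation $v$, and a request $S$. Let $u^t$ be the expectation of $v(A_i)$ given iteration $t$, $v_i=v$, and $S_i=S$. Her cumulative regret against a $3/16$ share is
$$R^T=\sum_{t=1}^T\Big(\tfrac3{16}\,v(S)-u^t\Big).$$

**Theorem 3.** *For every $i$, $v$, $S$, and $T$, we have $R^T\le 84\,m\,v(S)$.*

*Proof sketch.* By the mirror argument, the buyer receives at least half the value of the items on which she beats both the threshold and all earlier real scores. Unless a competing score reaches the cap $t$, her own samples can be treated as copies of these competitors. Exchanging the roles of the copies covers $S$ with two or three sets, which gives a $3/8$ share. The probabilities of reaching the cap have a bounded sum over $t$. The full proof is in Appendix B. ∎

The probabilities in this proof decay geometrically, so one could also use a single iterate $t=\Theta(\log(m/\varepsilon))$ in place of the average. Combining the three theorems gives the main result.

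**Theorem 4.** *Let $\varepsilon\in(0,1)$, $\delta=\varepsilon/200$, and $T=\lceil84m/\delta\rceil$. With the requests of Algorithm 1, SD-Jr is $(16/3+\varepsilon)$-competitive. In expectation, it uses $O(mn^2)$ samples, $O(m^2n^4/\varepsilon^2)$ queries, and time polynomial in $n$, $m$, and $1/\varepsilon$. The same ratio holds with worst-case bounds that are larger by a factor $O(1/\varepsilon)$.*

## 5 Adversarial orders and strategic buyers

The guarantee of [6] holds even if the order is chosen by an adversary who sees all valuations and all random choices. Using only the pattern $(1,1)$ recovers this guarantee efficiently.

**Theorem 5.** *For every $\varepsilon\in(0,1)$, there is a $(6+\varepsilon)$-competitive algorithm against such an adversary, whose running time, including samples and queries, is polynomial in $n$, $m$, and $1/\varepsilon$.*

Buyers may also misreport their valuations. The assignment technique of [4, 15], applied to online algorithms in [3], removes this incentive.

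**Theorem 6.** *Suppose that each $\mathcal D_i$ is given as a list $\Theta_i$ of rational-valued valuations with rational probabilities. There is a $(16/3+\varepsilon)$-competitive online mechanism that is truthful and individually rational for every outcome of its random choices. Its expected running time is polynomial in $m$, $1/\varepsilon$, the total length of the lists, and the bit length of the numbers involved.*

Both proofs are in Appendix C.

## 6 Conclusions and future works

We showed that a constant-factor prophet inequality for subadditive buyers is attainable in polynomial time from samples, with a ratio below $6$ when the order is known. The optimal ratio for known orders lies between $2$ and $16/3$, and we do not determine it. Our truthful mechanism needs explicit distributions and uses personalized bundle prices. It would be interesting to know whether item prices can achieve a constant ratio, and whether one sample per buyer suffices, as it does for XOS valuations [10].

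## Appendix A. Omitted Proofs for the Request Rule

*Proof of Theorem 1.* Fix a profile $v$ with $\mu>0$, since profiles with $\mu=0$ contribute nothing. Steps 2 and 3 depend only on $v$, and not on $i$.

If $q_j^\ell>\mu$, no demand set contains $j$, because dropping $j$ loses at most $v_k(\{j\})\le\mu$ in value. The price of $j$ then decreases. Otherwise, it increases by at most $\eta n\le\mu$. Hence all prices are at most $2\mu$. Since $q_j^{L+1}\ge\eta\sum_\ell(d_j^\ell-1)$, we get
$$\frac1L\sum_\ell d_j^\ell\le1+\frac{2\mu}{\eta L}\le1+\delta. \tag{1}$$

Next, $(q_j^{\ell+1})^2\le(q_j^\ell)^2+2\eta\, q_j^\ell(d_j^\ell-1)+\eta^2n^2$. Summing over $\ell$ and using $q_j^1=0$ gives
$$\sum_\ell q_j^\ell(d_j^\ell-1)\ge-L\eta n^2/2 .$$
Comparing each demand set with that buyer's bundle in an optimal allocation gives
$$\sum_k v_k(S_k^\ell)-\sum_j q_j^\ell d_j^\ell\ \ge\ \mathrm{opt}(v)-\sum_j q_j^\ell .$$
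Since $\mathrm{opt}(v)\ge\mu$, the last two inequalities imply
$$\frac1L\sum_\ell\sum_k v_k(S_k^\ell)\ \ge\ \mathrm{opt}(v)-\frac{\eta mn^2}{2}\ \ge\ \Big(1-\frac\delta2\Big)\mathrm{opt}(v). \tag{2}$$

When $v_i\sim\mathcal D_i$, the completed profile has law $\bigotimes_k\mathcal D_k$ for every $i$. Take expectations in (1) and (2), and multiply by the factor $1/(1+\delta)$ from Step 4. The load is at most $1$, and the value is at least $\frac{1-\delta/2}{1+\delta}\mathrm{OPT}\ge(1-2\delta)\mathrm{OPT}$. A call makes $n$ value queries and $nL$ demand queries. ∎

## Appendix B. Omitted Proofs for SD-Jr

Let $\gamma=\ln(5/3)$ and $\rho=1/(2\gamma)$. As $\gamma>0.5108$, we have $\rho<49/50$, and so
$$\frac53\sum_{d\ge0}\rho^d\le84 .$$
Define $\tau_{ij}=\sum_{k<i}x_{kj}$ and $w_{ij}=e^{\gamma\tau_{ij}}$. The load bound gives $1\le w_{ij}\le5/3$.

**Lemma 7.** *For every buyer $i$ and item $j$,*
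$$\frac54\sum_{k<i}x_{kj}w_{kj}+\frac34\sum_{k\ge i}x_{kj}w_{kj}\le\rho\,w_{ij}.$$

*Proof.* We have $x_{kj}w_{kj}\le\int_{\tau_{kj}}^{\tau_{k+1,j}}e^{\gamma z}\,dz$ and $\tau_{n+1,j}\le1$. The left-hand side is therefore at most
$$\frac54\int_0^{\tau_{ij}}e^{\gamma z}\,dz+\frac34\int_{\tau_{ij}}^1e^{\gamma z}\,dz=\frac{\frac54(w_{ij}-1)+\frac34\left(\frac53-w_{ij}\right)}{\gamma}=\frac{w_{ij}}{2\gamma}.\qquad∎$$

*Proof of Theorem 2.* We prove the first claim by induction on $t$. It is clear for $t=0$. For $t\geq1$, the induction hypothesis shows that each recursive call for buyer $k$ returns an independent copy of $g_k^{t-1}\mathbf 1_{U\cap S}=b_k^{t-1}\mathbf 1_U$. Restriction to $U$ commutes with maxima, so the output is distributed as $g_i^t\mathbf 1_U$.

For the cost, fix an item $j$. We claim that, starting from any call for buyer $i$, the expected number of calls at recursion depth $d$ whose set contains $j$ is at most $\rho^dw_{ij}$. For $d=0$, this holds because $w_{ij}\ge1$. A call for buyer $i$ makes, in expectation, at most $5/4$ calls for each $k<i$ and at most $3/4$ calls for each $k\ge i$. Each of these retains $j$ with probability at most $x_{kj}$, and then continues with fresh randomness. Lemma 7 gives the inductive step.

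Say that a call is *active* if it passes Step 1. An active call has a nonempty set contained in $U$. Summing over $d$ and $j\in U$ shows that
$$\mathbb E[\text{number of active calls}]\le84\,|U|. \tag{3}$$
Each active call draws at most $2n$ requests. ∎

The next two lemmas show that consecutive iterates differ only at the cap, and that the cap is rarely reached.

**Lemma 8.** *For $t\ge1$, the vector $\min\{b_i^t,t-1\}$ is distributed as $b_i^{t-1}$.*

*Proof.* For $t=1$, both vectors are zero. For $t\ge2$, in the notation of Definition 2,
$$\min\{b_i^t,t-1\}=\big(\mathbf 1_M+\min\{h,t-2\}\big)\mathbf 1_{S_i}.$$
Capping commutes with maxima. By induction, capping each copy of $b_k^{t-1}$ at $t-2$ yields a copy of $b_k^{t-2}$, and the copies remain independent. The right-hand side is thus the defining expression for $b_i^{t-1}$. ∎

**Lemma 9.** *For $t\ge1$, we have $\sum_{i,j}\Pr[b_{ij}^t=t]\le\frac53\,m\rho^{t-1}$.*

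*Proof.* Let $z_{ij}^t=\Pr[b_{ij}^t=t]$, so that $z_{ij}^1=x_{ij}$. For $t\ge2$, the event requires that $j\in S_i$ and that some sampled vector has $j$-th coordinate $t-1$. Independence and a union bound give
$$z_{ij}^t\le x_{ij}\Big(\frac54\sum_{k<i}z_{kj}^{t-1}+\frac34\sum_{k\ge i}z_{kj}^{t-1}\Big).$$
By induction and Lemma 7, $z_{ij}^t\le x_{ij}w_{ij}\rho^{t-1}$. The claim follows from $w_{ij}\le5/3$ and $\sum_i x_{ij}\le1$. ∎

Now fix $i$ and $t$. For independent $b_k\sim\beta_k^t$, a *past copy* is a vector distributed as $\max_{k<i}b_k$. A *future copy* is a vector distributed as $\max_{k\ge i}b_k$.

**Lemma 10.** *Let $O$ be the maximum of two past copies and one future copy. Draw a pattern $(r,s)$, and let $H$ be the maximum of $r$ past copies and $s$ future copies. Suppose that all copies are independent. Then, for every valuation $v$ and set $S$,*
$$\mathbb E\big[v(\{j\in S:H_j\ge O_j\})\big]\ge\tfrac38\,v(S).$$

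*Proof.* Let $f(r,s)$ be this expectation conditioned on the pattern. Take independent past copies $P_1,\dots,P_4$ and future copies $F_1,F_2$. Each row of the table specifies a pair $(H,O)$ with the correct joint law for its pattern.

| row | pattern | $H$ is the maximum of | $O$ is the maximum of |
|---|---|---|---|
| 1 | $(2,1)$ | $P_1,P_2,F_1$ | $P_3,P_4,F_2$ |
| 2 | $(2,1)$ | $P_3,P_4,F_2$ | $P_1,P_2,F_1$ |
| 3 | $(1,1)$ | $P_1,F_1$ | $P_2,P_3,F_2$ |
| 4 | $(1,1)$ | $P_2,F_2$ | $P_1,P_3,F_1$ |
| 5 | $(1,0)$ | $P_3$ | $P_1,P_2,F_1$ |

Every item satisfies $H_j\ge O_j$ in row 1 or in row 2. By subadditivity, $2f(2,1)\ge v(S)$.

Rows 3–5 use only $P_1,P_2,P_3,F_1,F_2$, and each of these vectors contributes to $H$ in one of these rows. For an item $j$, choose a vector among the five with the largest $j$-th coordinate. In the row where that vector contributes to $H$, we have $H_j\ge O_j$. Hence the three resulting sets cover $S$, and $2f(1,1)+f(1,0)\ge v(S)$.

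Averaging over the pattern gives
$$\tfrac14f(2,1)+\tfrac14\big(2f(1,1)+f(1,0)\big)\ge\big(\tfrac18+\tfrac14\big)v(S).\qquad∎$$

*Proof of Theorem 3.* Condition on $t$, $v_i=v$, and $S_i=S$. Define
$$P=\max_{k<i}b_k,\qquad P'=\max_{k<i}b_k',\qquad F'=\max_{k\ge i}b_k',\qquad O=\max\{P,P',F'\}.$$
By Theorem 2, $P$ and $P'$ are past copies and $F'$ is a future copy. These three vectors and $b_i$ are mutually independent, and $Y=\max\{P',F'\}$. Let $W=\{j\in S:b_{ij}>O_j\}$.

We begin with the mirror argument of [6]. Suppose that $j\in W$ and $P_j\le P'_j$. Then no earlier buyer exceeds $Y_j$, while buyer $i$ does, so $j\in A_i$. Exchanging $P$ and $P'$ preserves both the joint law and the set $W$. The sets $W\cap\{P\le P'\}$ and $W\cap\{P'\le P\}$ therefore have the same law. They cover $W$, so
$$u^t\ge\tfrac12\,\mathbb E[v(W)]. \tag{4}$$

By Lemma 8, we may realize buyer $i$'s score as
$$b_i=\big(\mathbf 1_M+\min\{H,t-1\}\big)\mathbf 1_S,$$
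where $H$ is as in Lemma 10 and is independent of $O$. Let $E$ be the event that some coordinate of $O$ equals $t$. At most two copies of each buyer's score enter $O$, so Lemma 9 gives $\Pr[E]\le\frac{10}3m\rho^{t-1}$.

Outside $E$, each $O_j$ is an integer no larger than $t-1$. For $j\in S$, the condition $b_{ij}>O_j$ is then equivalent to $H_j\ge O_j$. By Lemma 10 and monotonicity,
$$\mathbb E[v(W)]\ge\Big(\tfrac38-\Pr[E]\Big)v(S).$$
Together with (4), this yields
$$u^t\ge\Big(\tfrac3{16}-\tfrac53\,m\rho^{t-1}\Big)v(S).$$
Summing over $t$ proves the theorem. ∎

*Proof of Theorem 4.* The iteration $t$ is uniform and independent of the valuations and requests. Theorem 3 thus gives
$$\mathbb E[v_i(A_i)\mid v_i,S_i]\ge\big(\tfrac3{16}-\delta\big)v_i(S_i).$$
Since $\sum_k\mathbb E|S_k|\le m$, and likewise for the sets $S_k'$, inequality (3) bounds the expected number of active calls by $168m$. The algorithm therefore draws $O(mn)$ requests in expectation, and Theorem 1 gives the resource bounds.

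For the worst-case version, stop allocating as soon as the number of active calls exceeds $252m/\delta$. Conditioned on $(v_i,S_i)$, the expected number of active calls in the uninterrupted run is at most $84(2m+|S_i|)\le252m$. By Markov's inequality, the run is interrupted with conditional probability at most $\delta$. Since $A_i\subseteq S_i$, this costs buyer $i$ at most $\delta\,v_i(S_i)$ in expectation.

In both versions, Theorem 1 shows that the expected welfare is at least
$$\big(\tfrac3{16}-2\delta\big)(1-2\delta)\,\mathrm{OPT}\ \ge\ \big(\tfrac3{16}-3\delta\big)\mathrm{OPT}\ \ge\ \frac{\mathrm{OPT}}{16/3+\varepsilon}.\qquad∎$$

## Appendix C. Omitted Proofs for Adversarial Orders and Strategic Buyers

*Proof of Theorem 5.* Replace each request by $\varnothing$ independently with probability $\delta$, so that the load is at most $1-\delta$. Run SD-Jr with the pattern $(1,1)$ only and with $T=\lceil2m/\delta^2\rceil$. The scores no longer depend on the order, and we assign each buyer her own independent random choices in advance.

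Lemma 8 is unchanged. The analogue of Lemma 7 is $\sum_kx_{kj}\le1-\delta$, with all weights equal to $1$. The same inductions then show that $\sum_{i,j}\Pr[b_{ij}^t=t]\le m(1-\delta)^{t-1}$, and that a call with set $U$ generates at most $|U|/\delta$ active calls in expectation.

Condition on $t$, $v_i=v$, and $S_i=S$. Let $X$ be the maximum of the other buyers' real scores and of one additional independent sample from $\beta_i^t$. By Lemma 8, we may write $b_i=(\mathbf 1_M+\min\{H,t-1\})\mathbf 1_S$, where $H$, $X$, and $Y$ are independent and identically distributed.

In every arrival order, buyer $i$ receives each item with $b_{ij}>Y_j\ge X_j$. Unless a coordinate of $Y$ equals $t$, her bundle therefore contains
$$\{j\in S:H_j\ge Y_j\ge X_j\}.$$
The six sets obtained by permuting $H,X,Y$ have the same law and cover $S$. Her expected value is thus at least $\big(\frac16-m(1-\delta)^{t-1}\big)v(S)$, and averaging over $t$ gives at least $(\frac16-\delta)v(S)$.

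The total number of active calls does not depend on the order. As in Theorem 4, stopping after $3m/\delta^2$ of them costs at most a further $\delta\,v(S)$. The expected welfare is at least $(\frac16-2\delta)(1-\delta)(1-2\delta)\mathrm{OPT}$. Taking $\delta$ to be a small enough constant multiple of $\varepsilon$ completes the proof. ∎

*Proof of Theorem 6.* Draw $t$ and $Y$ as in SD-Jr. Before buyer $i$ reports, independently simulate Step 3 of Algorithm 3 for each $\theta\in\Theta_i$. This gives a bundle $B_\theta$ of remaining items for each $\theta$. Then solve the transportation problem
$$\max_\pi\ \sum_{\theta,\theta'\in\Theta_i}\pi(\theta,\theta')\,\theta(B_{\theta'}),$$
where $\pi$ ranges over distributions on $\Theta_i\times\Theta_i$ whose two marginals are $\mathcal D_i$.

An optimal dual solution $(\lambda,p)$ satisfies $\lambda(\theta)+p(\theta')\ge\theta(B_{\theta'})$, with equality on the support of the optimal $\pi$. Shifting $\lambda$ and $p$ by opposite constants, we may assume that $\min_{\theta'}p(\theta')=0$. If the buyer reports $\theta$, draw $\theta'\sim\pi(\cdot\mid\theta)$ and sell her $B_{\theta'}$ at price $p(\theta')$.

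The menu of bundles and prices does not depend on her report. By complementary slackness, a truthful report always yields a utility-maximizing entry of this menu. One entry is free, so her utility is nonnegative. This proves truthfulness and individual rationality.

Under truthful reporting, $\theta'$ has law $\mathcal D_i$ conditioned on the past and on the whole menu. Given $t$, $Y$, and the remaining items, the bundle sold therefore has the same law as in SD-Jr. By induction on $i$, the joint law of $t$, $Y$, and the remaining items is the same in the mechanism and in SD-Jr.

The diagonal coupling is feasible for the transportation problem. Hence buyer $i$'s expected value is at least $\mathbb E\big[\sum_\theta\mathcal D_i(\theta)\,\theta(B_\theta)\big]$, which is her expected value in SD-Jr. The ratio follows from Theorem 4. The running time follows from Theorems 1 and 2 and from the polynomial size of the linear programs. ∎
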